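\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[shortlabels]{enumitem}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\Se}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

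\title{Spherical billiards: periodic orbits and Weyl's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for all periods, how a billiard with piecewise smooth boundary on $\Se^2$ can have a set of periodic orbits of positive measure. Along almost every periodic orbit the flat reflections compose to $\pm{\rm Id}$, while the curved ones cancel, either in pairs or within families of confocal conics. In a convex domain no such cancellation is possible, and the only mechanism left is that found in rational lunes. This proves Ivrii's conjecture, and Weyl's two-term formula, for all smooth convex domains of $\Se^2$ whose boundary curvature is positive almost everywhere.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega$ be a domain of the unit sphere $\Se^2\subset\R^3$ bounded by finitely many $C^\infty$ arcs, and let $N_D$ and $N_N$ be the counting functions of its Dirichlet and Neumann eigenvalues. Weyl's two-term formula is
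\begin{equation}\label{weyl}
N_{D}(\lambda)=\frac{|\Omega|}{4\pi}\lambda-\frac{|\partial\Omega|}{4\pi}\sqrt\lambda+{\rm o}(\sqrt\lambda),\qquad
N_{N}(\lambda)=\frac{|\Omega|}{4\pi}\lambda+\frac{|\partial\Omega|}{4\pi}\sqrt\lambda+{\rm o}(\sqrt\lambda).
\end{equation}
For a smooth boundary it holds under the \emph{nonperiodicity condition}, which requires the periodic billiard trajectories to form a set of measure zero \cite{iv,sava}. Ivrii conjectured that Euclidean domains always satisfy this condition. It was proved for period three in \cite{ry,vo} and for period four in the plane in \cite{gk}, and a proof for all periods in the plane has recently appeared \cite{plane}.

On the sphere the condition may fail. Freitas and Salavessa showed that it fails for a lune precisely when the angle is a rational multiple of $\pi$, and studied the consequences for P\'olya's conjecture \cite{fs}. It also fails for the octant, and for smooth convex domains obtained by rounding the corners of rational lunes \cite{gu}. In these examples the periodic trajectories only meet geodesic parts of the boundary. Blumen, Kim, Nance and Zharnitsky proved that this is always so for open sets of orbits of period three \cite{bknz}, and billiards with geodesic walls are studied in \cite{go}. As far as we know, the problem has remained open for higher periods, even for smooth convex domains of positive curvature.

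The purpose of this article is to solve it for all periods and all $\Omega$. We only consider trajectories which meet the boundary transversally and at smooth points, as the others form a null set. At a reflection, let $\kappa$ be the geodesic curvature of the boundary with respect to the inward normal, and $\varphi\in(0,\pi)$ the angle between the trajectory and the boundary. The reflection is \emph{curved} if $\kappa\ne0$, and \emph{flat} if $\kappa$ vanishes there to infinite order. Its \emph{mirror} is the Taylor series of the boundary at that point.

\begin{thmx}[Cancellation of curved reflections]\label{thmA}
Outside a set of measure zero, every periodic trajectory in $\Omega$ has only flat and curved reflections, and satisfies the following.
\begin{enumerate}[\rm 1)]
\item The ordered product of the orthogonal reflections of $\R^3$ in the flat mirrors is $\pm{\rm Id}$.
\item Once the flat reflections are unfolded, the sequence of curved reflections can be reduced to the empty one by repeatedly deleting either
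\begin{enumerate}[\rm a)]
\item two consecutive reflections, from opposite sides, at equal or antipodal points of equal or antipodal mirrors, or
\item a run of consecutive reflections in confocal conics, each of which is hit as many times from the inside as from the outside.
\end{enumerate}
\item The curved reflections split into pairs with opposite values of $\kappa/\sin^3\varphi$. In particular,
\[
\sum_i\frac{\kappa_i}{\sin^3\varphi_i}=0 .
\]
\end{enumerate}
\end{thmx}

\begin{remark}
Confocal conics cannot be omitted from the statement. In Section~\ref{example} we construct a smooth domain with an open set of orbits of period four whose reflections are all curved, no two of them being antipodal.
\end{remark}

When the curvature has one sign no pairing is possible, and so the lunes are typical of all exceptions.

\begin{thmx}[Convex and dispersing billiards]\label{thmB}
Assume that $\kappa\geq0$ on $\partial\Omega$, or that $\kappa\le0$ on $\partial\Omega$, and let $\Pi$ be the set of periodic trajectories which meet the boundary. Then, outside a null set, the trajectories in $\Pi$ have only flat reflections. Furthermore,
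\begin{enumerate}[\rm 1)]
\item if $\kappa\neq0$ almost everywhere, then $\Pi$ has measure zero;
\item if the boundary is piecewise analytic, then $\Pi$ has positive measure if and only if some trajectory in $\Pi$ meets only geodesic sides and the product of the corresponding reflections is $\pm{\rm Id}$.
\end{enumerate}
\end{thmx}

\begin{corx}[Two-term Weyl formula]\label{corC}
Let $\Omega\subset\Se^2$ be convex, with $C^\infty$ boundary and $\kappa>0$ almost everywhere. Then \eqref{weyl} holds. In particular, both P\'olya inequalities $N_D(\lambda)\le|\Omega|\lambda/4\pi\le N_N(\lambda)$ hold for all large $\lambda$.
\end{corx}

\begin{remark}
By the examples in \cite{gu}, convexity and smoothness alone do not imply nonperiodicity. Our results are restricted to $\Se^2$, and we make no claim in higher dimensions.
\end{remark}

At a density point of the periodic set, a composition of reflections is the identity as a formal power series. We show that, if nothing can be deleted, the outgoing line is not even a rational function of the incoming one. For algebraic mirrors we do this by computing Galois groups. For transcendental mirrors we prove that each of them contributes a new transcendental element.

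The use of complex mirrors in this problem, and the role of confocal conics, come from Glutsyuk's classification of planar complex billiards with an open set of quadrilateral orbits \cite{g1}. We rely on his theorem on polynomially integrable billiards \cite{g2}, which builds on the work of Bialy and Mironov \cite{bm}. Our use of K\"ahler differentials follows Ax \cite{ax}, and is combined with Abel's elimination argument from web geometry. The results in \cite{plane} are not used.

The paper is organised as follows. Section~\ref{sec2} introduces formal chains of reflections and states the main result about them, Theorem~\ref{main}. The results above are deduced from it in Section~\ref{sec3}. Theorem~\ref{main} is proved for algebraic mirrors in Section~\ref{sec4}, and in general in Section~\ref{sec5}. The two appendices contain the computations needed in these sections.

\section{Chains of reflections}\label{sec2}

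\subsection{Notation and definitions}
We denote by $\ip{\cdot}{\cdot}$ the standard bilinear form, over any field. An oriented great circle is represented by its pole $n\in\Se^2$, and its velocity at a point $x$ is $v=n\times x$. A mirror is a unit-speed curve $x(s)$, with frame $\tau=x'$, $\nu=x\times\tau$, so that $\tau'=-x+\kappa\nu$ and $\nu'=-\kappa\tau$. The poles before and after a reflection at $x(s)$ are
\begin{equation}\label{refl}
n^-=\cos\varphi\,\nu+\sin\varphi\,\tau,\qquad n^+=\cos\varphi\,\nu-\sin\varphi\,\tau .
\end{equation}
Both $n^-$ and $n^+$ pull the area form back to $ds\wedge d\cos\varphi$.

Projectively, $\ell=[n]$ is a line of the complex plane of the points $[x]$, or a point of the \emph{dual plane}. The lines through $x$ form a line $x^\perp$ of the dual plane, the \emph{pencil} of $x$, on which the reflection at $x$ acts linearly. The conic $\ip nn=0$ is the \emph{absolute}.

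\subsection{Conics}\label{conics}
A conic $Q$ is given by $\ip{Ax}x=0$, where $A$ is real symmetric of signature $(2,1)$, and its inside is $\ip{Ax}x<0$. The dual conic is the zero set of $q(n)=-\ip{{\rm adj}(A)n}{n}$. Conics are \emph{confocal} if their forms $q$ span the same space together with $\ip nn$.

For a unit vector $n$ and $x\in Q\cap n^\perp$, put $J(x,n)=\ip{Ax}{n\times x}/\ip xx$. Then $J^2=q(n)$, and $J$ takes opposite values at the two points of $Q\cap n^\perp$. Writing $Ax=a\nu$, we have $J(x,n^\pm)=\pm a\sin\varphi$ and $\det A=a^3\kappa$. Thus the reflection preserves $q$, and with it every confocal form. Moreover,
\begin{equation}\label{weight}
\frac{\kappa}{\sin^3\varphi}=\frac{\det A}{J(x,n^+)^3},
\end{equation}
and the sign of $J(x,n^+)$ tells us from which side $Q$ is hit.

Let $\mu=q(n)/\ip nn$, and let $\Bbbk$ be an algebraic closure of $\C(\mu)$. Consider the curve $\ip nn=1$, $q(n)=\mu$ over $\Bbbk$. If $Q$ is not a circle, it completes to a smooth curve $\cE$ of genus one. If $Q$ is a circle it consists of two parallels, and $\cE\cong\Bbbk^*$ will be one of them. For each conic of the confocal family fix a square root $j\in\Bbbk$ of the value of its form, and let $R$ be the reflection at the point where $J(x,n^-)=j$. The reflection at the other point is $R^{-1}$.

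Each $R$ preserves $\mu$ and the area form, and hence the invariant differential of $\cE$. It is therefore a translation of $\cE$. In particular these maps commute, as is classical \cite{ve}.

\subsection{Formal chains}
\begin{definition}
A \emph{chain} of length $k$ consists of real formal mirrors $x_1,\dots,x_k$ with $\kappa_i(0)\ne0$, and of real formal power series $n_0,\dots,n_k$, $s_i$, $\varphi_i$ in two variables $z_1,z_2$. We require that $n_0$ be a formal chart of $\Se^2$, that $s_i(0)=0$ and $\sin\varphi_i(0)\neq0$, and that $n_{i-1}$ and $n_i$ be related by \eqref{refl} at $x_i=x_i(s_i)$. The chain is \emph{closed} if $n_k=gn_0$ for some $g\in SO(3)$.
\end{definition}

\begin{definition}
A \emph{cancelling pair} consists of consecutive reflections with $x_{i+1}=\pm x_i$ as power series. A \emph{balanced run} is a non-empty run of reflections in confocal conics, each of which is hit equally often from both sides. A chain is \emph{reduced} if it contains neither.
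\end{definition}

The reverse of a reduced chain is reduced, and so is any run of consecutive reflections in it.

\begin{thm}\label{main}
A reduced chain of positive length is not closed.
\end{thm}

\section{Proof of Theorems~\ref{thmA} and~\ref{thmB}}\label{sec3}

\subsection{From periodic orbits to chains}
\begin{proof}[Proof of Theorem~\ref{thmA}]
Zeros of $\kappa$ of finite order are isolated, so the trajectories which meet them form a null set. For each $k\ge1$, almost every fixed point of the $k$-th iterate of the billiard map is a Lebesgue density point of the set of such fixed points. A smooth function vanishes to infinite order at a density point of its zero set. At these points we thus have $n_k=n_0$ as formal series.

A flat mirror acts on poles as the half-turn about its constant normal $\nu$, which is minus the orthogonal reflection. We unfold it by applying this half-turn to all later mirrors and poles; this agrees with the usual unfolding up to the antipodal map. We obtain a closed chain, where $g^{-1}$ is the product of the half-turns.

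A cancelling pair returns the incoming pole, and its two values of $\kappa/\sin^3\varphi$ are opposite. By Section~\ref{conics} a balanced run also returns the incoming pole, and by \eqref{weight} its reflections can be paired in the same way. Deleting either of them gives a shorter closed chain with the same $g$, and leaves the other reflections unchanged. By Theorem~\ref{main} we can continue until no reflection is left. This proves 2) and 3), and gives $n_0=gn_0$, which is 1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB} and Corollary~\ref{corC}]
If $\kappa$ has one sign, Theorem~\ref{thmA} 3) excludes curved reflections. The trajectories which meet a null subset of the boundary form a null set, and this gives 1). On an analytic arc which is not geodesic $\kappa\ne0$ almost everywhere, so the condition in 2) is necessary by Theorem~\ref{thmA} 1). Conversely, under this condition all nearby trajectories return to their initial great circle, and are periodic. Finally, a domain as in Corollary~\ref{corC} contains no great circle, so it satisfies the nonperiodicity condition and \eqref{weyl} follows from \cite{iv,sava}.
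\end{proof}

\subsection{An example}\label{example}
Take two parallels in the northern hemisphere. An eastward great circle whose summit lies above both, at longitude $\psi$, crosses the upper one at $\psi\pm a$ and the lower one at $\psi\pm b$. Here $0<a<b<\pi/2$ depend only on its inclination. Reflect it from above in the upper and then in the lower parallel, and next from below in the same order. The inclination is preserved, and the summit moves to $\psi+2a$, $\psi+2a+2b$, $\psi+2b$ and back to $\psi$.

For $\psi=0$ the vertices have longitudes $a$ and $a+2b$ on the upper parallel, and $2a+b$ and $b$ on the lower one. None lies in the interior of a side. We may therefore place behind each vertex a small smooth obstacle, bounded near the vertex by the parallel. The complement of the four obstacles has an open set of orbits of period four.

\section{Algebraic mirrors}\label{sec4}

A mirror is \emph{algebraic} if it lies on an irreducible projective curve, which is then real and of degree at least two. Otherwise it is \emph{transcendental}. We write $f\sim g$ in a field $F$ if $fg$ is a square in $F^*$. The \emph{odd curves} of a rational function on the dual plane are those along which it has odd order. Forms of even degree are regarded as functions up to squares.

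\subsection{A single mirror}
Let $M$ be an algebraic mirror of degree $d\ge3$, let $\ell$ be a generic line and let $L=\C(\ell)$. The points $x,y,\dots$ of $M\cap\ell$ generate a Galois extension $Y^+$ of $L$ with group $S_d$ \cite[Chapter III, \S1]{acgh}. Its quadratic subfield is $L(\sqrt\Delta)$, where $\Delta$ is the discriminant. It is branched along the dual curve $M^\vee$, where inertia is generated by a transposition. Any other branch curve is the pencil of a singular point, and the cycle lengths of inertia there are the multiplicities of the branches at that point.

For a function $t$ on the dual plane, $t^x$ denotes its value at the reflection of $\ell$ at $x$. By biduality, for generic $x\in M$ the pencil $x^\perp$ is simply tangent to $M^\vee$ at $[\nu]$, and is otherwise transversal to any given curve.

\begin{thm}[Glutsyuk {\cite{g2}}]\label{glu}
Let $M$ be an irreducible algebraic curve which is neither a line nor the absolute. Suppose that a non-constant rational function on the dual plane has poles only on the absolute, and that its restriction to $x^\perp$ is invariant under the reflection at $x$, for generic $x\in M$. Then $M$ is a conic.
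\end{thm}

In the terminology of \cite{g2}, the hypothesis says that $M^\vee$ generates a rationally integrable angular billiard.

\begin{lemma}\label{exact}
Let $S$ be a finite union of curves, not contained in the absolute. Then $S\cap x^\perp$ is not invariant under the reflection at a generic $x\in M$. Consequently, if $t$ has an odd curve other than the absolute, there is no $u\in L$ with $t^x\sim u$ in $L(x)$.
\end{lemma}
\begin{proof}
Let $\Phi$ be a reduced equation of $S$. Its roots on $x^\perp$ are simple, except possibly for the fixed point $[\nu]$. If the set of roots is invariant, then $\Phi$ is invariant up to sign, and $\Phi^2/\ip nn^{\deg\Phi}$ contradicts Theorem~\ref{glu}. If $t^x\sim u$, then away from $[\nu]$ the reflection exchanges the traces on $x^\perp$ of the odd curves of $t$ and of $u$. Their union is thus invariant.
\end{proof}

\begin{lemma}\label{weak}
Assume that $t$ has an odd curve other than the absolute, and that $t^x\sim t^y$ in $Y^+$ for some $x\ne y$. Then $d=4$, $t^xt^y\sim\Delta$ in $L(x,y)$, and $t\not\sim\Delta$ in $L$.
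\end{lemma}
\begin{proof}
By symmetry the hypothesis holds for all pairs. If $t^x\sim u\in L$ in $Y^+$, then $t^x\sim u$ or $t^x\sim u\Delta$ in $L(x)$, which contradicts Lemma~\ref{exact}. Hence the Galois group of $Y^+(\sqrt{t^x})$ over $L$ is a non-split central extension of $S_d$ by $\{\pm1\}$. It splits over the stabiliser of $x$, by taking the lifts which fix $\sqrt{t^x}$. Thus transpositions lift to involutions. If $d\ne4$, disjoint transpositions have a common fixed point, so their lifts commute. After adjusting signs, the lifts of the adjacent transpositions then satisfy the Coxeter relations, and the extension splits.

Therefore $d=4$, and lifts of disjoint transpositions do not commute. In $L(x,y)$ we have $t^xt^y\sim1$ or $t^xt^y\sim\Delta$. In the first case, the transposition of the two remaining points has a unique lift fixing both $\sqrt{t^x}$ and $\sqrt{t^y}$. This lift would commute with the lifts of $(x\,y)$, so the second case holds.

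Finally, suppose that $t=\Delta$, and let $S$ be the union of its odd curves. A point of $M$ has multiplicity at most three, so inertia has order one or three along every curve outside $S$. The order of $\Delta^x$ thus has the same parity on all sheets over such a curve. Let $S'$ be the union of those for which it is odd. Then $(S\cup S')\cap x^\perp$ is the union of $S\cap x^\perp$ and its reflection, which contradicts Lemma~\ref{exact}.
\end{proof}

We need two further lemmas, both proved in Appendix~\ref{ApA}. For a cubic we write $Nt=\prod_x t^x\in L$.

\begin{lemma}\label{cubic}
If $d=3$, the three elements $\Delta^x$ are multiplicatively independent modulo squares in $Y^+$. Each of $\Delta$, $N\Delta$ and $\Delta\cdot N\Delta$ has an odd curve of degree at least three.
\end{lemma}

\begin{lemma}\label{block}
Consider a run of reflections in confocal conics which is not balanced. Let $\ell$ and $\ell'$ be its first and last lines, and $Y$ the field generated by all its lines and points. There is $\sigma\in\Gal(Y/\C(\ell))$ with $\sigma\ell'\ne\ell'$ and the following property. If $\mu$ is non-constant on some odd curve of $t$, and $t'$ is a product, possibly empty, of dual forms of conics not confocal with the run, then
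\[
t(\ell')\,t(\sigma\ell')\not\sim t'(\ell)\quad\mbox{in }Y.
\]
\end{lemma}

\subsection{Galois groups along a chain}
Consider a reduced chain of algebraic mirrors. We divide it into \emph{steps}, each of which is either one reflection in a curve of degree at least three, or a maximal run in confocal conics, called a \emph{block}. Let $\ell_0,\dots,\ell_m$ be the lines which separate the steps, and $L_j=\C(\ell_j)$. Let $Y_j$ be the field generated by the projective points and lines of step $j$, and $Y_j^+$ and $Y_j^-$ its Galois closures over $L_{j-1}$ and $L_j$, respectively. Put $F_j=L_0Y_1\cdots Y_j$.

If step $j$ is not a block we denote its point by $x_j$, so that $Y_j=L_{j-1}(x_j)=L_j(x_j)$. If it is a block, then by Section~\ref{conics} the field $Y_j=Y_j^\pm$ is obtained from $L_{j-1}$, and also from $L_j$, by adjoining the square roots of its dual forms.

The \emph{characters} of a step are its discriminant in the first case, and the non-empty products of its distinct dual forms in the second. They define the quadratic subfields of $Y_j^\pm$. Their odd curves include the dual of a mirror of the step, and consist only of such duals and lines.

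Step $j$ is a \emph{repetition} if steps $j-1$ and $j$ use the same curve of degree $d\geq3$. Then $x_j\ne x_{j-1}$, and we let $\Gamma_j\cong S_{d-1}$ be the stabiliser of $x_{j-1}$ in $\Gal(Y_j^+/L_{j-1})$. In all other cases $\Gamma_j$ is the whole of this Galois group.

\begin{proposition}\label{galois}
For a reduced chain of algebraic mirrors with $m\ge1$ steps the following hold.
\begin{enumerate}[\rm a)]
\item $\Gal(F_{m-1}Y_m^+/F_{m-1})=\Gamma_m$. If $m\geq3$, or if $m=2$ and there is no repetition, then $F'Y_1^-$ and $F'Y_m^+$ are linearly disjoint over $F'=L_1Y_2\cdots Y_{m-1}$.
\item Let $m\geq2$ and let $t$ be a character of step $m$. Then $t(\ell_{m-1})\not\sim h$ in $F_{m-1}$ for all $h\in L_0$. If $m\ge3$ and the first step is a block or a cubic, the same holds for all $h\in Y_1$.
\end{enumerate}
In particular, $L_m\not\subset L_0$.
\end{proposition}

\begin{proof}
The last statement follows from a), since some element of $\Gamma_m$ moves $\ell_m$. For a block this is in Lemma~\ref{block}. Otherwise, the reflections of a generic line at two distinct points are distinct. We prove a) and b) by induction on $m$, for all chains at once. We may thus apply them to shorter subchains and to their reverses.

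\smallskip
a) This is clear if $m=1$, and if $m=2$ with a repetition. In the other cases the groups of $Y_1^-$ and $Y_m^+$ over $F'$ are known by induction, and are symmetric groups or powers of $\Z/2$. Every non-trivial quotient of such a group maps onto $\Z/2$. If disjointness fails, we therefore have $t_1(\ell_1)\sim t_m(\ell_{m-1})$ in $F'$, for characters of the first and last steps. For $m=2$ this is impossible, as their odd curves differ. For $m\ge3$ it contradicts b) for the steps $2,\dots,m$. Disjointness gives the stated Galois group, because $F_{m-1}\subset F'Y_1^-$.

\smallskip
b) We first draw two consequences from a). Let $j<m$, and let $Z$ be $Y_j$, or a Galois extension of $Y_j^+$ whose degree is a power of two, possibly one. Put $Z_i=Y_{i+1}\cdots Y_{j-1}Z$, so that $Z_{j-1}=Z$ and $Z_0=F_{j-1}Z$.

\begin{enumerate}[(i)]
\item \emph{If $u\in Z$ is a square in $Z_{i-1}$ but not in $Z_i$, then $u\sim t_i(\ell_i)$ in $Z_i$ for a character $t_i$ of step $i$. Moreover, this step is a block, or a cubic which is repeated in step $i+1$.}
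\end{enumerate}
For steps of these two types the first assertion is clear. Consider any other step. If $i=j-1$ and $Z\supset Y_j^+=Y_i^-$, then $Z_{i-1}=Z_i$. Otherwise, by a), the group $\Gal(Z_iY_i^-/Z_i)$ is a normal subgroup, of index a power of two, of a symmetric group on at least three points, one of which is $x_i$. It contains the alternating group and is thus primitive. Hence $Z_{i-1}=Z_i(x_i)$ contains no quadratic extension of $Z_i$.

\begin{enumerate}[(i),start=2]
\item \emph{Let $Z$ be Galois over $L_{j-1}$, and let $\rho\in\Gal(Z_0/F_{j-1})$ have order three. If $f\in Z$ and $f\sim h$ in $Z_0$ for some $h\in F_{j-1}$, then $f\sim\rho f$ in $Z$.}
\end{enumerate}
Indeed, $u=f\cdot\rho f$ is a square in $Z_0$. If it is not a square in $Z$, take $i$ as in (i). Since $\rho$ preserves $Z_i$ and fixes $t_i$, in $Z_i$ we get $1\sim u\cdot\rho u\cdot\rho^2u\sim t_i^3\sim u$, a contradiction.

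\smallskip
Now put $c=m-1$, and suppose that $t(\ell_c)\sim h$ in $F_c$, with $h$ as in b). Note that $h\in F_{c-1}$.

\smallskip
\emph{Case 1: step $c$ is a block.} By a), the automorphism $\sigma$ in Lemma~\ref{block} extends so as to fix $F_{c-1}$. Thus $u=t(\ell_c)t(\sigma\ell_c)\in Y_c$ is a square in $F_c$. If it is not a square in $Y_c$, apply (i) with $Z=Y_c$. Statement b) for the reversed steps $c,\dots,i$ forces $i=c-1$, and then step $c-1$ is a block. In either case $u\sim t'(\ell_{c-1})$ in $Y_c$, where $t'$ is $1$ or a character of the previous block. As blocks are maximal, this contradicts Lemma~\ref{block}.

\smallskip
\emph{Case 2: step $c$ is neither a block nor the repetition of a cubic.} Then $\Gamma_c$ contains a $3$-cycle which moves $x_c$. By (ii) with $Z=Y_c^+$, the hypothesis of Lemma~\ref{weak} holds. So $d=4$, and $t^xt^y\sim\Delta$ in $L_{c-1}(x,y)$ for all $x\neq y$.

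If step $c$ is not a repetition, then conjugating the relation gives $t^x\sim h\sim t^y$ in $F_{c-1}(x,y)$. So $\Delta$ is a square in this field, contradicting $\Gamma_c=S_4$.

If it is a repetition, the assumptions in b) give $h\in F_{c-2}$. Take $x=x_c$ and $y=x_{c-1}$, so that $t^y=t(\ell_{c-2})$. Then
\[
\Delta(\ell_{c-1})\sim h\,t(\ell_{c-2})\in F_{c-2}.
\]
This holds in $F_c$, and hence in $F_{c-1}$, since $[F_c:F_{c-1}]=3$. By (ii) with $Z=Y_{c-1}^+$, the function $\Delta$ itself satisfies the hypothesis of Lemma~\ref{weak}, which that lemma excludes.

\smallskip
\emph{Case 3: step $c$ is the repetition of a cubic.} Let $y=x_{c-1}$, $x=x_c$ and $x'$ be its points on $\ell_{c-1}$. Taking norms from $F_c$ to $F_{c-1}$ shows that $u=t^xt^{x'}\in Y_{c-1}$ is a square in $F_{c-1}$. By Lemma~\ref{weak} it is not a square in $Y_{c-1}$. Apply (i) with $Z=Y_{c-1}$. Statement b) for the reversed steps $c-1,\dots,i$ forces $i=c-2$. Thus $c\ge3$, and
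\begin{equation}\label{norm}
t^xt^{x'}\sim t'(\ell_{c-2})=t'^{\,y}\quad\mbox{in }Y_{c-1},
\end{equation}
where $t'$ is a character of step $c-2$, which is a block or the same cubic. It follows that $(tt')^y\sim Nt$. By Lemma~\ref{exact}, $t\sim t'$ as functions on the dual plane, and so $Nt$ is a square in $Y_{c-1}$. By Lemma~\ref{cubic} this is impossible for $t'=\Delta$. Hence step $c-2$ is a block, and $\Gamma_{c-1}=S_3$.

Let $Z$ be obtained from $Y_{c-1}^+$ by adjoining the square roots of the three conjugates of $\Delta(\ell_{c-1})$ over $L_{c-2}$. It contains $Y_c$. By Lemma~\ref{cubic}, $\Gal(Z/L_{c-2})$ is the wreath product $S_2\wr S_3$, acting on the six possible values of $(x_{c-1},x_c)$. The group over $F_{c-2}$ maps onto $S_3$, and so has an element of order three. Since $h\in F_{c-2}$, (ii) shows that the values of $t(\ell_c)$ for two choices with different first points are equivalent in $Z$. The wreath product is transitive on such pairs of choices, so all six values are equivalent. By \eqref{norm}, $t'(\ell_{c-2})$ is then a square in $Z$. But the quadratic subfields of $Z$ are given by $\Delta$, $N\Delta$ and $\Delta\cdot N\Delta$, while the odd curves of $t'$ are conics. This contradicts Lemma~\ref{cubic}.
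\end{proof}

\section{Transcendental mirrors}\label{sec5}

\subsection{Background and notation}
We now index by single reflections again, and put $L_i=\C(n_i)$. Embed $\C[[z_1,z_2]]$, with its two derivations, in an algebraically closed differential field $\U$ with constants $\C$ in which every finite-dimensional integrable linear system has a fundamental matrix. Such a field is obtained by iterating algebraic and Picard--Vessiot extensions \cite[Appendix D]{ps}. Let $\cD$ be the $\U$-span of the two derivations. A bar denotes algebraic closure in $\U$.

We shall use the Wronskian lemma: a subfield which is stable under a derivation is linearly disjoint, over its own constants, from the constants of any larger field \cite{ko}.

Let $\partial_i\in\cD$ be a non-zero derivation with $\partial_is_i=0$, and let $K_i=\ker\partial_i$. This is an algebraically closed field containing the coordinates of $x_i$, $\tau_i$ and $\nu_i$. For $f\in K_i$ there is $f'\in K_i$ with $Df=f'Ds_i$ for all $D\in\cD$. Put
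\[
Y_i=K_i(e^{\sqrt{-1}\varphi_i})=K_iL_{i-1}=K_iL_i .
\]
If the mirror is transcendental, then $x_i$ is Zariski dense in the sphere. So is $\nu_i$, since $\kappa_i\ne0$.

From now on $d$ is the K\"ahler differential of $\U$ over $\C$. For a subfield $F$ we denote by $\U dF$ the span of the differentials of its elements. Recall that elements are algebraically independent if and only if their differentials are linearly independent. A \emph{contact form} is a form which vanishes on $\cD$. The Lie derivative $\nabla_D$ is a flat connection on contact forms, and a form is \emph{horizontal} if all $\nabla_D$ annihilate it.

For a transcendental mirror $i$, let $V_i$ be the $K_i$-span of the contact forms $\theta_f=df-f'ds_i$, $f\in K_i$, and let $\cV_i=\U V_i$. The form $\omega_i=\ip{\nu_i}{dx_i}$ is a non-zero element of $V_i$. Since $\nabla_D\theta_f=(Ds_i)\theta_{f'}$, the space $\cV_i$ is stable under $\nabla$, and $V_i$ is the kernel of $\nabla_{\partial_i}$ in it. We have
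\begin{equation}\label{split}
\U dY_i=\U dL_{i-1}\oplus\cV_i=\U dL_i\oplus\cV_i .
\end{equation}
For an algebraic mirror $\overline{L}_{i-1}=\overline{L}_i$, and we put $\cV_i=0$. Let $A_j$ be the algebraic closure of the field generated by $L_0$ and the fields $K_i$ of the transcendental mirrors $i\le j$. It contains $L_0,\dots,L_j$, and by \eqref{split} the contact forms in $\U dA_j$ are exactly those in $\sum_{i\le j}\cV_i$.

Finally, $x_i$ is proportional to $n_{i-1}\times n_i$. Hence, for a transcendental mirror,
\begin{equation}\label{dep}
L_i\subset A_{i-1}\quad\Longrightarrow\quad 0\neq\omega_i\in\cV_i\cap\sum_{j<i}\cV_j .
\end{equation}

The following lemma is proved in Appendix~\ref{ApB}.

\begin{lemma}\label{field}
Let mirror $i$ be transcendental. No non-zero element of $\overline L_i\,d\overline L_i$ is congruent, modulo $\U dL_{i-1}$, to an $\overline L_i$-linear combination of horizontal forms in $V_i$.
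\end{lemma}

\subsection{Independence of contact forms: proof of Theorem~\ref{main}}

\begin{proposition}\label{indep}
In a reduced chain the sum of the spaces $\cV_i$ is direct.
\end{proposition}

\begin{proof}
Suppose not, and let $b$ be the first index for which $W=\cV_b\cap\sum_{i<b}\cV_i$ is non-zero. Let $c<b$ be the previous transcendental index. Put $A=A_{c-1}$, $H=\overline{Y}_c$ and $F=AH$, and note that $\overline L_c=\overline L_{b-1}\subset H$.

\smallskip
\emph{Step 1: $\partial_b$ is not proportional to $\partial_i$ for any transcendental $i<b$.} Otherwise $K_b=K_i$. Equating the area forms, we find that $\partial_i$ annihilates $\cos\varphi_i-s_b'\cos\varphi_b$, where $s_b'\in K_i^*$. So $L_{b-1}$, and with it $L_c$, is algebraic over $Y_i$. If $i<c$, then \eqref{dep} contradicts the minimality of $b$.

Let then $i=c$. If $b=c+1$, both $x_b$ and $x_c$ are orthogonal to $n_c$ and $\partial_cn_c$, and we have a cancelling pair. If $b>c+1$, the line $[n_{b-1}]$ is an algebraic function of $[n_c]$. The vectors $n_{b-1}$, $\partial_cn_{b-1}$ and $\partial_c^2n_{b-1}$ are all orthogonal to $x_b$, and so are linearly dependent. In the dual plane $\partial_c$ has the direction of $x_c^\perp$, which is transcendental over $L_c$. The dependence therefore holds in every direction. Thus the local map $[n_c]\mapsto[n_{b-1}]$ takes lines to lines, and is projective. This contradicts Proposition~\ref{galois} for the mirrors between $c$ and $b$.

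\smallskip
\emph{Step 2: $W$ has a basis of horizontal forms.} Each element of $\cV_i$ is annihilated by a monic polynomial in $\nabla_{\partial_i}$. Let $\theta\in W$. Eliminating its components in $\bigoplus_{i<b}\cV_i$ one after the other, we see that it is annihilated by an operator whose principal symbol is a product of powers of the $\partial_i$, with $i<b$ transcendental. It is also annihilated by one whose symbol is a power of $\partial_b$. By Step 1 these two binary forms are coprime, so the derivatives of $\theta$ span a finite-dimensional space. This space has a horizontal basis by the choice of $\U$.

Let $(\eta_\alpha)$ be a horizontal basis of $W$. Then $\eta_\alpha\in V_b$. Its components $\eta_{\alpha,i}$ in the direct sum $\bigoplus_{i<b}\cV_i$ are horizontal as well, so $\eta_{\alpha,i}\in V_i$. In particular
\begin{equation}\label{eta}
\eta_\alpha\in K_b\,dK_b\cap F\,dF .
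\end{equation}

\smallskip
\emph{Step 3: $[x_b]$, $[\nu_b]$ and $[\tau_b]$ are defined over $F$.} The two coordinate derivations of $L_0$ preserve $F$ and $FK_b$. If $[x_b]$ is not defined over $F$, the reduced ring $FK_b\otimes_FFK_b$ has a minimal prime modulo which the two copies $x$ and $\tilde x$ of this point are distinct. Minimal primes are stable under derivations. We thus obtain a differential field containing $F$ and two copies $K$ and $\tilde K$ of $K_b$.

Let $\partial$ be a non-zero combination of the two derivations with $\ip{\partial n_{b-1}}{x}=0$. It annihilates $K$. On $\tilde K$ it is a non-zero multiple of $f\mapsto f'$, because $\ip{\partial n_{b-1}}{\tilde x}\neq0$. By the Wronskian lemma, $K$ and $\tilde K$ are linearly disjoint over $\C$. But by \eqref{eta} the non-zero form $\eta_\alpha$ belongs to both $K\,dK$ and $\tilde K\,d\tilde K$, a contradiction. The claims about $[\nu_b]$ and $[\tau_b]$ follow by differentiation.

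\smallskip
\emph{Step 4: a valuation.} In the rest of the proof $n=n_{b-1}$ and $L=L_{b-1}$, while $x,\tau,\nu,\kappa,s$ refer to mirror $b$. Let $\ord$ be the order of vanishing at $\varphi_b=0$ on $Y_b$. It is trivial on $K_b$, and $\varepsilon=\ip n\tau$ has order one. The residue of $n$ is $\nu$, which is Zariski dense, so $\ord$ is also trivial on $L$.

By Step 1 and the Wronskian lemma, $K_c$ and $K_b$ are linearly disjoint over $\C$. So $\cV_c\cap\cV_b=0$, and by \eqref{split} the fields $H$ and $Y_b$ are algebraically independent over $L$. Extend $\ord$ to $G=HK_b$, first by the Gauss extension with respect to a transcendence basis of $H$ over $L$, and then algebraically. The result is trivial on $H$. The algebraic part of the extension is therefore unramified, so that the value group is $\Z$ and the valuation ring $\cO$ is a localisation of the ring $H[K_b]$. In the residue field, $H$ and $K_b$ are algebraically independent over $L$, and thus linearly disjoint over $\overline L$.

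Let $\delta$ be any derivation of $H$ over $L_{c-1}$. Complete $(\eta_\alpha)$ to a $K_b$-basis of $V_b$. By \eqref{split} we may extend $\delta$ to $FK_b$ by requiring that it vanish on $A$ and on the added basis forms. Then $\eta_\alpha(\delta)=\eta_{\alpha,c}(\delta)\in H$, and so $\theta(\delta)\in H[K_b]$ for all $\theta\in V_b$. Differentiating $\ip nx=0$ gives
\[
\varepsilon\,\delta s=-P,\qquad P=\ip{\delta n}{x}+\ip{n}{\theta_x(\delta)}\in H[K_b].
\]
Since $\delta f=f'\delta s+\theta_f(\delta)$ for $f\in K_b$, the derivation $\delta$ preserves $G$, and $\varepsilon\delta$ preserves $\cO$. Moreover,
\[
\varepsilon\,\delta\varepsilon\equiv\ip{n}{\tau'}\,\varepsilon\,\delta s\equiv-\kappa P\pmod{\varepsilon}.
\]

\smallskip
\emph{Step 5: $P$ is not a unit.} If it were, we would have
\begin{equation}\label{drop}
\ord(\delta f)=\ord f-2\qquad\mbox{for all } f\in G^*\mbox{ with }\ord f\ne0 .
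\end{equation}
The field $C$ of constants of $\delta$ in $G$ would then lie in $\cO$. The ring $H[C]\subset\cO$ is stable under $\delta$, so by \eqref{drop} it has no element of odd order. The same is then true of the field $HC$. As $\delta$ vanishes on $A$, the Wronskian lemma gives $G\cap AH\subset HC$. But by Step 3 the product of $\varepsilon$ with some element of $K_b^*$ belongs to $G\cap AH$, and has order one. This is a contradiction.

Let $f_\alpha\in K_b$ be the coefficient of $\eta_\alpha$ in $\omega_b$. We have shown that, for all $\delta$,
\[
\ip{\delta n}{x}+\sum_\alpha f_\alpha\,\eta_{\alpha,c}(\delta)=0
\]
in the residue field. Choose an $\overline L$-linear map $\pi:K_b\to\overline L$ with $y=\pi(x)\ne0$, and extend it $H$-linearly, using linear disjointness. Then $\ip ny=0$, so the form $\ip{dn}{y}\in\overline L\,d\overline L$ is non-zero. Applying $\pi$ to the last identity shows that this form is congruent to $-\sum_\alpha\pi(f_\alpha)\eta_{\alpha,c}$ modulo $\U dL_{c-1}$. Since $\overline L=\overline L_c$, this contradicts Lemma~\ref{field}.
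\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If all mirrors are algebraic, this follows from Proposition~\ref{galois}. Otherwise let $b$ be the last transcendental index. If the chain were closed, we would have $\overline L_b=\overline L_k=\overline L_0\subset A_{b-1}$, and \eqref{dep} would contradict Proposition~\ref{indep}.
\end{proof}

\appendix

\section{Cubics and confocal conics}\label{ApA}

\subsection{Proof of Lemma~\ref{cubic}}
An irreducible cubic has nine, three or one flexes at smooth points, so a real one has a real flex. In gnomonic coordinates centred there, $M$ is given by $\eta=c\xi^3+{\rm O}(\xi^4)$ with $c\neq0$. Consider the lines $\eta=c(\epsilon^2a\xi+\epsilon^3b)$, and put $\xi=\epsilon X$. Up to errors which are holomorphic and ${\rm O}(\epsilon)$, the three points of intersection are the roots of $X^3-aX-b$, and the reflection at the root $X$ replaces $a$ by $6X^2-a$.

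In terms of one root $X$, the discriminant of this polynomial is $(4a-3X^2)(3X^2-a)^2$. After the reflection at $X$ it becomes
\[
(21X^2-4a)(3X^2-a)^2 .
\]
Fix $a=21$. For $b=-34$ the roots are $2$ and $-1\pm3\sqrt2$. As a function of $b$, the last expression has a simple zero for the first root, and does not vanish for the other two. By the implicit function theorem there is an arc $b=-34+{\rm O}(\epsilon)$ along which the three points are distinct, one of the $\Delta^x$ has odd order, and the other two have even order. By symmetry the three elements are independent modulo squares.

In the dual plane this arc is $(21\epsilon^2,-34\epsilon^3+\cdots)$, and has a cusp. It therefore lies on an irreducible curve of degree at least three, which is odd for $N\Delta$ and for $\Delta\cdot N\Delta$. For $\Delta$ we take the curve $M^\vee$. \qed

\subsection{Proof of Lemma~\ref{block}}
We use the notation of Section~\ref{conics}. Let $Q$ be a conic of the family, with translation $R$. We first prove that

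\smallskip
$(*)$ \emph{$R$ has infinite order, and for $m\ge2$ no $p\in\cE(\Bbbk)$ is such that both $p$ and $R^mp$ lie over duals of conics not confocal with $Q$.}

\smallskip
Here $p$ and $R^mp$ are points of the affine part of $\cE$. The point $p$ is defined over the function field of a smooth projective curve $E$, on which $\mu$ has some degree $e>0$. Let $x_j,x_{j+1}:E\to Q$ be the ends of the chord $R^jp$, and let $d_j$ be the degree of $x_j$.

Suppose that $Q$ is not a circle, so that the dual family has four distinct base points. The points $x_{j-1}$ and $x_{j+1}$ are the roots of the restriction of $q(n)-\mu\ip nn$ to $x_j^\perp$. This is a binary quadratic form whose coefficients have bidegree $(2,1)$ in $(x_j,\mu)\in\PP^1\times\PP^1$. They have no common zero, because a line contained in a member of the dual family joins two base points, whereas $x_j^\perp$ is tangent to $Q^\vee$. Hence
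\begin{equation}\label{degrees}
d_{j-1}+d_{j+1}=2d_j+e ,
\end{equation}
and in particular $R$ has infinite order.

On the dual of a non-confocal conic $\mu$ has degree two or four, as the base points on it come in conjugate pairs. If the chord $p$ runs over such a dual, then $d_0,d_1>0$ and $d_0+d_1\le e$. So $|d_1-d_0|<e$, and in the same way $|d_{m+1}-d_m|<e$. By \eqref{degrees} the numbers $d_{m+1}-d_m$ and $d_1-d_0$ differ by $me\geq2e$, a contradiction.

Suppose now that $Q$ is a circle about the third axis, and put $n_\pm=n^{(1)}\pm\sqrt{-1}\,n^{(2)}$. In the angular coordinate $\zeta$ on $Q$ we have $\zeta_j=\zeta_0\rho^j$, with $\rho$ non-constant. Up to constant factors, $\zeta_0\zeta_1=n_+/n_-$ and $\rho+2+\rho^{-1}=(n^{(3)})^2/(n_+n_-)$, where $n$ represents $p$. A real dual conic through a base point $n^{(3)}=n_\pm=0$ is transversal there to $n_\pm=0$, as otherwise it would belong to the family. So these points give no poles of $\rho+\rho^{-1}$. At a pole of order $r$ we then have $n^{(3)}\ne0$, and hence $|\ord(\zeta_0\zeta_1)|\le r$. In the same way $|\ord(\zeta_m\zeta_{m+1})|\le r$. As $\rho^{2m}=\zeta_m\zeta_{m+1}/(\zeta_0\zeta_1)$, we get $2mr\le2r$, a contradiction. This proves $(*)$.

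The run acts on $\cE$ as a translation $T$. Since it is not balanced, some conic occurs in $T$ through a power $R^N$ with $N\ne0$. Let $\sigma$ change the sign of the corresponding square root only. It replaces $T$ by $TR^{-2N}$, and so $\sigma\ell'\ne\ell'$.

Let $\Sigma$ be the set of points in the affine part of $\cE$ at which $t\circ T$ has odd order, together with any such points at infinity when $\cE$ has genus one. The generic level curve of $\mu$ meets an odd curve of $t$ transversally, so $\Sigma$ is finite and non-empty. The corresponding set for $t\circ TR^{-2N}$ is $R^{2N}\Sigma$. Considering the first and last points of $\Sigma$ in an orbit of $R^{2N}$, we see that the symmetric difference of the two sets contains points $p$ and $R^mp$ with $m\ge2$. If the relation in the lemma held, $t'$ would have odd order at both. In genus one its orders at infinity are even, as the map to the dual plane is ramified there. So both points would be affine and lie over the conics in $t'$, contradicting $(*)$. \qed

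\section{Proof of Lemma~\ref{field}}\label{ApB}

We drop the index $i$, and write $n=n^+$, $v=n\times x=\cos\varphi\,\tau+\sin\varphi\,\nu$ and $L=\C(n)$. Define $\omega'\in V$ by $\nabla_D\omega=(Ds)\omega'$. Put $\alpha=\ip\tau{dx}$ and $\gamma=\ip\nu{d\tau}$. Then $d\omega=\alpha\wedge\gamma$, so that $\omega'=\gamma-\kappa\alpha$. From \eqref{refl},
\[
dn^\pm=(\pm\sin\varphi\,\alpha-\cos\varphi\,\omega)\,x-(\gamma\pm d\varphi)\,n^\pm\times x ,
\]
where $d\varphi$ stands for $\cos\varphi\,d\sin\varphi-\sin\varphi\,d\cos\varphi$. Modulo the components of $dn^-$ we therefore have
\[
-\tfrac12\,dn\equiv\cos\varphi\,\omega\,x+(\omega'-\kappa\cot\varphi\,\omega)\,v .
\]
A non-zero element of $\overline L\,d\overline L$ is of the form $\ip{dn}y$, with $0\neq y\in\overline L^3$ and $\ip ny=0$. Congruent contact forms are equal. So, if the lemma fails,
\begin{equation}\label{key}
\big(\ip yx\cos\varphi-\kappa\ip yv\cot\varphi\big)\,\omega+\ip yv\,\omega'=\sum_\alpha g_\alpha\eta_\alpha ,
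\end{equation}
with $g_\alpha\in\overline L$ and horizontal $\eta_\alpha\in V$. We may take the latter to be linearly independent over $\C$, and hence over $K$.

\smallskip
\emph{The right-hand side vanishes.} Expand at $\varphi=0$. Since $\nu$ is Zariski dense, this valuation is trivial on $L$, and by Hensel's lemma $Y\overline L$ embeds in $K((\varphi))$ with $\overline L\subset K[[\varphi]]$. Let $\iota:\overline L\to K$ be the residue map, which is injective. The ring homomorphism $f\mapsto\iota(f)+\varphi\,\iota(f)'/\kappa$ agrees with the expansion modulo $\varphi^2$ on $n=\nu-\varphi\tau+{\rm O}(\varphi^2)$, and hence on all of $\overline L$.

The right-hand side of \eqref{key} has no pole, so $\ip yv$ vanishes at $\varphi=0$. Thus $\iota(y)$ is proportional to $x$, and we may normalise $y$ so that $\iota(y)=x$. Then $y=x+\varphi\tau/\kappa+{\rm O}(\varphi^2)$, and the left-hand side of \eqref{key} vanishes at $\varphi=0$. It follows that $\iota(g_\alpha)=0$, and so $g_\alpha=0$ for all $\alpha$.

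\smallskip
\emph{The point $[y]$ is a rational function of the line.} We have $\ip yv\ne0$, as $x$ is not algebraic over $L$. So $\omega'=\beta\omega$ with $\beta\in K$. Writing $n=a\nu-b\tau$ homogeneously, \eqref{key} shows that $y$ is proportional to
\begin{equation}\label{stroph}
(\kappa a-\beta b)(a^2+b^2)\,x+ab\,(a\tau+b\nu).
\end{equation}
The algebraic function $[n]\mapsto[y]$ thus has a rational branch on $x^\perp$, which is a generic line of the dual plane. By Bertini's irreducibility theorem it is rational. Write it as $[P(n)]$, where the components of $P$ are coprime forms. By \eqref{stroph} their degree is three if $\beta\ne0$, and two if $\beta=0$. Also, $P(n)$ is proportional to $n$ when $a^2+b^2=0$, and hence on the whole absolute. Therefore
\[
P(n)\times n=\ip nn\,X(n),\qquad X\neq0,\qquad \ip{X(n)}{n}=0 ,
\]
with $X$ polynomial. By \eqref{stroph}, the restriction of $\ip{X(n)}x$ to $x^\perp$ is proportional to $ab$ if $\beta\neq0$, and to $b$ if $\beta=0$.

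If $\beta=0$, then $X$ is linear and $X(n)=n\times w$ with $w$ constant and non-zero. At $n=\nu$ we get $\ip w\tau=0$. So $\ip wx$ is constant, and the mirror is algebraic.

If $\beta\neq0$, then $X$ is quadratic and $X(n)=n\times Bn$ for a constant matrix $B$. At $n=\nu$ and $n=\tau$ we get $\ip{B\nu}\tau=\ip{B\tau}\nu=0$. The difference of these identities shows that the axis of the antisymmetric part of $B$ is orthogonal to $x$, and their sum that $\ip{B\nu}\nu$ is constant. As $x$ and $\nu$ are Zariski dense, $B$ is scalar and $X=0$. In both cases we have a contradiction. \qed

\end{document}
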